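# A Near-Optimal Composition Theorem for Randomized Communication Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

This paper determines, up to polylogarithmic factors, the randomized communication complexity of a composed problem whose outer and inner parts are both arbitrary. Let $g$ be a nonconstant partial Boolean function on $n$ bits, and let $f$ be a two-party function that neither player can evaluate alone. With IP denoting inner product on $O(\log n)$ bits, we prove
$$\mathrm R(g\circ\mathrm{IP}\circ f)=\widetilde\Theta\big(\mathrm R^{\rm dt}(g)\cdot\mathrm R(f)\big).$$
The lower bound extends to search problems $g$, for which it is false without a middle layer. Earlier randomized lifting theorems gain only a factor governed by the discrepancy of the inner function. Earlier theorems for arbitrary inner functions cover special outer functions, or weaker measures than query complexity. Our proof cuts a protocol along its instances rather than between its players, and shows that about a $1/\mathrm R(f)$ fraction of the communication crosses this cut as information.

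# 1 Introduction

Chakrabarti, Cormode, Kondapally and McGregor [9] proved their streaming lower bounds in two steps. They bounded the information cost of one instance of AUGMENTED-INDEX, and then used a direct sum argument to handle the OR of many instances. This pattern goes back to [11, 3] and underlies many lower bounds in communication and streaming. Both steps are usually tailored to the problem at hand. We ask what is true in general: if an arbitrary outer problem is applied to the answers of many instances of an arbitrary inner problem, do the two complexities multiply?

**Background, Composition, and a New Lower Bound.** Write $\mathrm R$ for randomized communication complexity and $\mathrm R^{\rm dt}$ for randomized query complexity. Players can solve $g\circ f$ by running a decision tree for $g$ and answering each query with a protocol for $f$. Two lines of work ask whether this is optimal.

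The first allows any $f$ and restricts $g$. It includes direct sum theorems [4], direct product theorems [8], XOR lemmas [20, 15] and gap-majority lemmas [18]. These rest on protocol compression, for which an almost tight theorem was recently announced [21]. For general $g$, Sawettamalya [17] gave a composition theorem whose scaling factor is roughly the square root of the total influence of $g$. That factor can be far below $\mathrm R^{\rm dt}(g)$.

The second allows any $g$ and restricts $f$. These are the lifting theorems, known for the index gadget [14] and for gadgets of small discrepancy [12, 16]. The factor gained is logarithmic in the inverse discrepancy. For a function such as set disjointness, this is exponentially smaller than $\mathrm R(f)$. Chattopadhyay et al. [12] conjectured that lifting holds for all sufficiently hard gadgets, with a factor equal to their information complexity. They observed that this would unify the two lines.

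We obtain both factors at once, at the price of a logarithmic-size middle layer. In $g\circ\mathrm{IP}_b\circ f$, each input bit of $g$ is the inner product modulo 2 of two $b$-bit strings, and each bit of those strings is the answer to an instance of $f$. The formal version of the following statement is Theorem 2.1.

**Theorem 1.1** (Informal)**.** *For every outer problem $g$ on $n$ bits, every nontrivial inner function $f$, and $b=\Theta(\log n)$, solving $g\circ\mathrm{IP}_b\circ f$ requires $\mathrm R^{\rm dt}(g)\cdot\mathrm R(f)$ bits of communication, up to factors polylogarithmic in the input length.*

Middle layers were used for the same purpose in query complexity [6, 2]. There, the instances remain independent throughout a computation. In a communication protocol, a single message can correlate all of them.

**Ramifications: Lifting with Any Amount of Hardness.** Every nontrivial $f$ becomes, after a change that costs only logarithmic factors, a gadget that lifts all query lower bounds with the full factor $\mathrm R(f)$. The theorem applies to search problems, so it contains a near-linear direct sum theorem as the case where $g$ is the identity. It also gives the corresponding pass–space lower bound for streaming algorithms, with passes in either direction.

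We do not settle the conjecture of [12] for gadgets without the IP layer. At our level of generality, however, some middle layer is necessary: Appendix B shows that without one the theorem fails by a polynomial factor.

**Highlights.** The main step is an exchange of players (Section 4). Split the instances of $f$ into two halves. Publish Alice's inputs in the first half and Bob's inputs in the second. A new player who knows only the *answers* in the first half can now impersonate Bob, and one who knows only the answers in the second half can impersonate Alice. This gives an ordinary protocol for $g\circ\mathrm{IP}_b$. It is as long as the original, but it should reveal about $\mathrm R(f)$ times less information. If so, we can compress it and apply a known lifting theorem. The conditioning used here is familiar from direct sum and XOR arguments [4, 20, 15]. We use it to run a protocol between different parties.

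The difficulty is that the hard distribution for $g$ may correlate the answers arbitrarily, whereas direct sum arguments need independence. We therefore bound the information under uniform answers, with an exponentially small tail (Section 3). The tail is strong enough to survive conditioning on any input to $g$.

Section 2 prepares a hard distribution for $f$. It uses a near-linear compression theorem in a form that tolerates inexact priors. In view of [21], we claim no priority for near-linear compression. Appendix A proves the form we need.

# 2 Predictions and a Hard Distribution

The output of a protocol must be determined by its public coins and transcript. Subscripts on $\mathrm R$ and $\mathrm R^{\rm dt}$ denote worst-case error, with default $1/3$. Throughout, $f$ is a partial Boolean function in which each player has $m$ input bits. We call $f$ *nontrivial* if neither player's input alone determines its value. A search problem may have a promise, outside which every output is valid.

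Logarithms are binary, while entropy and divergence are in nats. We write $\mathrm h^2(\alpha,\beta)=\sum_w(\sqrt{\alpha(w)}-\sqrt{\beta(w)})^2$. Then $\mathrm h^2\le D_{KL}$, and total variation distance is at most $\mathrm h$. A number in $[0,1]$ also denotes the Bernoulli distribution with that mean.

**Theorem 2.1** (Main Theorem)**.** *There is a constant $c$ with the following property. Let $n\ge2$ and $b=2\lceil c\log n\rceil$. For every search problem $g$ on $n$ bits, every nontrivial $f$, and every $\varepsilon\in(0,1/2)$,*
$$\mathrm R^{\rm dt}_{\varepsilon+0.1}(g)\le\Big(1+\frac{\mathrm R_\varepsilon(g\circ\mathrm{IP}_b\circ f)}{\mathrm R(f)}\Big)\log^{O(1)}(2nm).$$
*If $g$ is a nonconstant partial Boolean function, then $\mathrm R(g\circ\mathrm{IP}_b\circ f)$ equals $\mathrm R^{\rm dt}(g)\,\mathrm R(f)$ up to a factor of $\log^{O(1)}(2nm)$.*

We use the following lifting theorem as a black box.

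**Theorem 2.2** ([12])**.** *There is a constant $c_0$ such that, for $n\ge2$, $b\ge c_0\log n$, $\varepsilon>0$, and every search problem $g$ on $n$ bits,*
$$\mathrm R^{\rm dt}_{\varepsilon+0.01}(g)=O\big(1+\mathrm R_\varepsilon(g\circ\mathrm{IP}_b)/b\big).$$

It is convenient to work with a version of information cost that is defined on each input separately.

**Definition 2.3.** A *protocol with predictions* of length $\ell$ specifies, for each value of the public string, a complete binary tree of depth $\ell$. Each internal node is owned by one player. At every internal node $v$, Alice's input determines a number $p_v\in[0,1]$ and Bob's determines a number $q_v\in[0,1]$. The owner's number is the probability that the next bit is 1. The other number is the listener's *prediction*. The *surprise* is the random variable
$$S=\sum_{v\text{ on the path}}\mathrm h^2(p_v,q_v).$$
The predictions are *public* if the listener's number never depends on the listener's input.

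If predictions are the true conditional probabilities under an input distribution, then $\mathbb E S$ is at most the sum of the two players' information costs. The next theorem allows arbitrary predictions.

**Theorem 2.4** (Compression)**.** *Consider a protocol with predictions of length $\ell\ge2$, with public string $r$ and transcript $T$. Let $s\ge1$ and $\varepsilon\in(0,1/2)$. Using at most $(s/\varepsilon)\log^{O(1)}(\ell/\varepsilon)$ bits, the players can produce transcripts $T_A$ and $T_B$, respectively, such that on every input the law of $(r,T_A,T_B)$ is within total variation distance $\varepsilon+\Pr[S>s]$ of the law of $(r,T,T)$. If the predictions are public, then $T_A=T_B$ is determined by the public coins and the bits sent.*

We need a distribution on which a little surprise buys only a little knowledge of $f$. Its construction follows the forecasting approach of Ben-David and Blais [5].

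A *forecast* is a number $\phi\in[-1,1]$ that one player, selected by the public string, computes from that player's input, the public string and the transcript. Put $F=(-1)^{f(X,Y)}$ and $K=10^5$. A distribution on the domain of $f$ is *$(s,\ell,\eta)$-hard* if, under it, every protocol with predictions of length at most $\ell$ and every forecast satisfy
$$\mathbb E[F\phi-\phi^2]\le K\,\mathbb E[\min(S/s,1)]+\eta.\tag{1}$$

**Lemma 2.5.** *There is a constant $c_1$ such that, if $\ell\ge2$, $0<\eta\le1/2$ and $1\le s\le\mathrm R(f)/\log^{c_1}(\ell/\eta)$, then an $(s,\ell,\eta)$-hard distribution exists.*

*Proof.* Each protocol with a forecast has a payoff $\mathbb E[F\phi-\phi^2-K\min(S/s,1)]$ on each input. The payoff vectors form a convex set, since public coins can mix protocols. If none has all its coordinates above $\eta$, a separating hyperplane gives the desired distribution.

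Suppose instead that some protocol has payoff above $\eta$ on every input. Fix an input and put $\lambda=\mathbb E[F\phi]\le1$. Then
$$\lambda>\mathbb E\phi^2+K\,\mathbb E\min(S/s,1)+\eta.$$

We compute $f$ in $J=O(\log(1/\eta))$ phases, indexed by the powers of two $k\le2000/\eta$. In phase $k$, the players simulate $k$ independent runs together, using Theorem 2.4 with budget $s$ and error $1/(100J)$. Each announces the sum of his or her forecasts, rounded to an integer. If the total has absolute value at least 500, they stop and output its sign as the value of $F$.

Let $k^*$ be the first phase with $k^*\lambda\ge1000$. Then $k^*\lambda<2000$ and $\sum_{k\le k^*}k\lambda<4000$. The surprise in phase $k$ exceeds $s$ with probability at most $k\lambda/K$. The simulations through phase $k^*$ therefore contribute error at most $0.05$.

In an exact simulation, $F$ times the sum of the forecasts has mean $k\lambda$ and variance at most $k\lambda$. Stopping with the wrong sign, or failing to stop in phase $k^*$, requires a deviation of at least 499. By Chebyshev's inequality, these events have total probability at most $6000/499^2<0.03$.

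Hence $\mathrm R(f)\le s\log^{O(1)}(\ell/\eta)$, a contradiction for large $c_1$. □

**Corollary 2.6.** *There is a constant $c_2$ such that the following holds for $\ell,N\ge2$ and $1\le s\le\mathrm R(f)/\log^{c_2}(\ell N)$. There are $(s,\ell,1/N)$-hard distributions $\nu_A$ and $\nu_B$ under which $f(X,Y)$ is a uniform bit, independent of $X$ under $\nu_A$ and independent of $Y$ under $\nu_B$.*

*Proof.* Take an $(s,\ell,\eta)$-hard $\mu$, where $\eta$ is a small constant times $N^{-2}$. Let $\beta(x)=\mathbb E_\mu[F\mid X=x]$. Applying (1) to the empty protocol and $\phi=\beta(X)/2$ gives $\mathbb E\beta^2\le4\eta$.

To sample $\nu_A$, draw $X$ from $\mu$ conditioned on $|\beta(X)|<1$. Then draw a uniform bit $z$, and draw $Y$ from $\mu$ conditioned on $X$ and $f(X,Y)=z$. The distance from $\mu$ is at most $4\eta+\sqrt\eta$. Payoffs have absolute value at most $K+2$, so $\nu_A$ satisfies (1) with $O(\sqrt\eta)\le1/N$ in place of $\eta$. The construction of $\nu_B$ is symmetric. □

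# 3 A Direct Product Argument

We now show that $C$ bits of communication reveal only $O(C/s+1)$ information about the answers to independent instances, except with exponentially small probability. The random sets in the proof come from Braverman, Rao, Weinstein and Yehudayoff [8].

**Theorem 3.1.** *There is a constant $c_3\ge1$ with the following property. Let $N$ be even, let $s\ge1$, and let $\nu$ be $(s,C+2Nm,1/N)$-hard. Draw $(X_i,Y_i)_{i\le N}$ independently from $\nu$, and put $Z_i=f(X_i,Y_i)$. Let $T$ be the transcript of a deterministic protocol of length at most $C$, in which the speaker of each bit is fixed in advance. Then, for every $t>0$,*
$$\Pr\big[\,\Pr[Z\mid T,X]\ge e^t2^{-N}\big]\le\exp(C/s+1-t/c_3).$$
*The same holds with $Y$ in place of $X$.*

*Proof.* Let the event have probability $e^{-D}>0$, and let $\xi$ be the joint distribution conditioned on it. The divergence of $\xi$ from the original distribution is $D$. All entropies and mutual informations below are under $\xi$. We must show that $t=O(C/s+D+1)$. Nonnegativity of divergence gives
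$$N\ln2-\mathrm H(Z\mid T,X)\ge\mathbb E_\xi\ln\big(2^N\Pr[Z\mid T,X]\big)\ge t.\tag{2}$$

Independently choose a uniform permutation $\sigma$ of $[N]$, a uniform $j_1\in[1,N/2]$, and a uniform $j_2\in[N/2+1,N]$. Put
$$\mathcal A=\sigma([j_1,N]),\qquad\mathcal B=\sigma([1,j_2]).$$
Choose $i$ uniformly in $\mathcal A\cap\mathcal B$, and let $W=(X_{\mathcal A\setminus i},Y_{\mathcal B\setminus i})$. The law of $(i,\mathcal A,\mathcal B)$ is unchanged if we instead set $i=\sigma(j_2)$, or $i=\sigma(j_1)$.

**Claim 3.2.** *On average over $(i,\mathcal A,\mathcal B)$,*

- (a) $D_{KL}(\xi_{X_iY_i}\|\nu)\le D/N$;
- (b) $\mathrm I(W:Y_i\mid X_i)\le2D/N$;
- (c) $\mathrm I(T:Y_i\mid W,X_i)\le2C/N$;
- (d) $\sum_{j\text{ sent by Alice}}\mathrm I(T_j:Y_i\mid T_{<j},W,X_i)\le2D/N$;
- (e) $\mathrm I(X:Y_i\mid T,W,X_i)\le2D/N$.

*The same bounds hold with the players exchanged.*

*Proof.* Part (a) is superadditivity of divergence from a product distribution.

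For the rest, set $i=\sigma(j_2)$, fix $\sigma$ and $j_1$, and sum over the $N/2$ values of $j_2$. Let $J=\sigma([N/2+1,N])\subseteq\mathcal A$ and $V=(X_{\mathcal A},Y_{[N]\setminus J})$. Note that $(W,X_i)=(X_{\mathcal A},Y_{\sigma([1,j_2-1])})$.

Each term in (b) is at most the expected divergence of $\xi(Y_i\mid W,X_i)$ from $\nu(Y_i\mid X_i)$. By the chain rule, these divergences sum to at most $D$. The terms in (c) sum to $\mathrm I(T:Y_J\mid V)\le C$.

Under the original distribution, $X$ and $Y$ are independent given $V$. By the rectangle property, they remain independent given $V$ and any prefix of $T$.

The terms in (d) sum to $\sum_j\mathrm I(T_j:Y_J\mid T_{<j},V)$. For a bit sent by Alice, the original conditional law of $T_j$ given $(T_{<j},V,Y_J)$ does not depend on $Y_J$. The $j$th summand is therefore at most the expected divergence of $\xi(T_j\mid T_{<j},V,Y_J)$ from that law. These divergences also sum to at most $D$.

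Finally, the terms in (e) sum to $\mathrm I(X:Y_J\mid T,V)$. This is at most $D$, because the two variables were conditionally independent originally.

Setting $i=\sigma(j_1)$ gives the symmetric statements. □

For fixed $(i,\mathcal A,\mathcal B)$, define a protocol with predictions for one instance $(x,y)$. Its transcript is $(W,T)$, of length at most $C+2Nm$. Alice owns the bits of $W$, and the bits of $T$ keep their owners. At a prefix $v$, set
$$p_v=\xi(\text{next bit is }1\mid v,X_i=x),\qquad q_v=\xi(\text{next bit is }1\mid v,Y_i=y).$$
Alice's forecast is $\phi=\frac12\mathbb E_\xi[F\mid T,W,X_i]$, where $F=(-1)^{Z_i}$. Undefined values are chosen arbitrarily.

Let $\tilde\xi$ be the law of $(X_i,Y_i,W,T)$ when this protocol runs on an input from $\nu$. Let $\delta$ be the divergence from $\tilde\xi$ of the corresponding marginal of $\xi$. By the chain rule, $\delta$ is the sum of the quantities in (a), (b), (d), and the mirror image of (d). Its average is at most $7D/N$.

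At each node, compare both $p_v$ and $q_v$ with $\xi(\text{next bit is }1\mid v,X_i,Y_i)$. The triangle inequality for $\mathrm h$ gives
$$\mathbb E_\xi S\le2\,\mathrm I(W,T:Y_i\mid X_i)+2\,\mathrm I(W,T:X_i\mid Y_i).$$
By (b) and (c), the average of this is at most $8(C+D)/N$.

We next transfer (1) from $\tilde\xi$ to $\xi$. Write $\tilde\xi-\xi=2\sqrt\xi\,(\sqrt{\tilde\xi}-\sqrt\xi)+(\sqrt{\tilde\xi}-\sqrt\xi)^2$. For every function $u$ with $|u|\le1$, Cauchy–Schwarz gives
$$|\mathbb E_{\tilde\xi}u-\mathbb E_\xi u|\le2\sqrt{\delta\,\mathbb E_\xi u^2}+\delta.$$
The function $u=F\phi-\phi^2$ satisfies $\mathbb E_\xi u=\mathbb E_\xi\phi^2$ and $|u|\le\frac32|\phi|$. Applying the inequality to it and to $\min(S/s,1)$, we obtain
$$\mathbb E_{\tilde\xi}[F\phi-\phi^2]\ge\tfrac12\mathbb E_\xi\phi^2-\tfrac{11}2\delta,\qquad\mathbb E_{\tilde\xi}\min(S/s,1)\le2\,\mathbb E_\xi S/s+2\delta.$$
By (1), the average of $\mathbb E_\xi\phi^2$ is therefore $O((C/s+D+1)/N)$.

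A bit whose sign has mean $\beta$ has entropy at least $\ln2-\beta^2$. Hence $\ln2-\mathrm H(Z_i\mid T,W,X_i)\le4\,\mathbb E_\xi\phi^2$. Given $X_i$, the bit $Z_i$ is a function of $Y_i$, so (e) lets us condition on all of $X$. On average,
$$\ln2-\mathrm H(Z_i\mid T,X,Y_{\mathcal B\setminus i})=O\big((C/s+D+1)/N\big).\tag{3}$$

To finish, put
$$e_j=\mathbb E_\sigma\big[\ln2-\mathrm H(Z_{\sigma(j)}\mid T,X,Z_{\sigma([1,j-1])})\big].$$
This sequence is nondecreasing, and by (2) its sum is at least $t$. Its average over $j>N/2$ is thus at least $t/N$. Since $(X,Y_{\mathcal B\setminus i})$ determines $Z_{\mathcal B\setminus i}$, that average is at most the left side of (3). Hence $t=O(C/s+D+1)$. □

# 4 Exchanging the Players

Put $N=nb$. An input to $g\circ\mathrm{IP}_b\circ f$ consists of $N$ *left* instances of $f$, with answers $a=(a_1,\dots,a_n)$, and $N$ *right* instances, with answers $a'=(a'_1,\dots,a'_n)$. Each block $a_j$ or $a'_j$ has $b$ bits. The input to $g$ is $\mathrm{IP}^n(a,a')=(\langle a_j,a'_j\rangle)_{j\le n}$.

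We take the constant $c$ of Theorem 2.1 large enough that
$$b\ge24c_3\ln(n+1),\qquad2^{b/4}\ge2n,\qquad4n2^{-b}\le0.01,\qquad b-2\ge c_0\log n.$$

**Lemma 4.1** (Exchange Lemma)**.** *Suppose $g\circ\mathrm{IP}_b\circ f$ has an $\varepsilon$-error public-coin protocol $\Pi$ of length $C\ge2$ in which the players alternate bits. Suppose $s$ satisfies the hypothesis of Corollary 2.6 with $\ell=C+2Nm$. Then*
$$\mathrm R_{\varepsilon+0.04}(g\circ\mathrm{IP}_{b-2})\le(1+C/s)\log^{O(1)}(2C).$$

*Proof.* We construct a protocol $\pi$ between Carol, who holds $a$, and Dave, who holds $a'$. Its public string $r$ contains the coins of $\Pi$. It also contains Alice's left inputs, drawn independently from the $X$-marginal of $\nu_A$, and Bob's right inputs, drawn independently from the $Y$-marginal of $\nu_B$.

For each left instance, Carol privately samples Bob's input from $\nu_A$, conditioned on Alice's input and on the answer prescribed by $a$. Dave likewise samples Alice's right inputs from $\nu_B$, with answers $a'$. Carol now knows Bob's whole input, and Dave knows Alice's. They run $\Pi$ in these roles. This solves $g\circ\mathrm{IP}_b$ with error at most $\varepsilon$ on every input.

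Fix $r$. For a transcript prefix $v$, let $\alpha_v(a)$ be the probability that Carol's sample is consistent with her bits in $v$. Define $\alpha'_v(a')$ similarly for Dave. The prefix occurs with probability $M(v)=\alpha_v(a)\alpha'_v(a')$.

Let $\bar\alpha_v$ and $\bar\alpha'_v$ be the averages of these functions over uniform $a$ and $a'$. Then $\bar M(v)=\bar\alpha_v\bar\alpha'_v$ is the probability of $v$ under uniform inputs. We use the next-bit probabilities of $\bar M$ as public predictions. Define
$$\rho_v(a)=\alpha_v(a)/\bar\alpha_v,\qquad\rho'_v(a')=\alpha'_v(a')/\bar\alpha'_v,$$
with $0/0=0$. For a parameter $t>0$, let $\mathcal E$ be the event that one of these ratios exceeds $e^t$ at some prefix of the transcript.

**Claim 4.2.** *Under uniform $(a,a')$, we have $\Pr[\mathcal E]\le2C\exp(C/s+1-t/c_3)$.*

*Proof.* The left instances are independent samples from $\nu_A$. Fix the right instances and the coins of $\Pi$. The first $j$ bits of $\Pi$ then form a deterministic protocol on the left instances. Given Alice's left inputs, $a$ is uniform. Given also the prefix $v$, its posterior is $2^{-N}\rho_v(a)$, because the consistency of Alice's bits with $v$ depends only on her own inputs. So Theorem 3.1 bounds the probability that $\rho_v(a)>e^t$. The same argument applies to $\rho'_v$. Take a union bound over both ratios and all $j\le C$. □

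For $u\in\{0,1\}^n$, let $\lambda_u$ be the uniform distribution on pairs with $\mathrm{IP}^n(a,a')=u$. This condition has probability about $2^{-n}$, so direct conditioning would destroy Claim 4.2. Instead we treat low and high Fourier levels separately, as in the block composition method [19].

**Claim 4.3.** *For some $t=O(C/s+\log(2C))$, we have $\Pr_{\lambda_u}[\mathcal E]\le0.01$ for every $u$.*

*Proof.* All unmarked probabilities and expectations here are under uniform inputs. For $J\subseteq[n]$, put $\chi_J=(-1)^{\sum_{j\in J}\langle a_j,a'_j\rangle}$. We have $\Pr[\mathrm{IP}^n=u]\ge2^{-n}(1-2^{-b})^n\ge2^{-n-1}$. Expanding the indicator of this event gives
$$\Pr_{\lambda_u}[\mathcal E]\le2\sum_{J\subseteq[n]}\big|\mathbb E[\chi_J\mathbf 1_{\mathcal E}]\big|.\tag{4}$$
Each term is at most $\Pr[\mathcal E]$.

For a second bound, fix $r$ and a full transcript $v$. Let $U_v(a)$ equal $\rho_v(a)$ if Carol's ratio is at most $e^t$ at every prefix of $v$, and 0 otherwise. Define $U'_v(a')$ similarly. Then
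$$\mathbb E[\chi_J\mathbf 1_{\overline{\mathcal E}}\mid r]=\sum_v\bar M(v)\,\mathbb E_{a,a'}\big[\chi_J\,U_v(a)\,U'_v(a')\big].$$
Both functions take values in $[0,e^t]$ and have mean at most 1, so their $L_2$ norms are at most $e^{t/2}$. Orthogonality of the Hadamard matrix bounds each inner expectation by $e^t2^{-b|J|/2}$ in absolute value. Since $\sum_v\bar M(v)=1$ and $|\mathbb E\chi_J|=2^{-b|J|}$, it follows that
$$\big|\mathbb E[\chi_J\mathbf 1_{\mathcal E}]\big|\le2e^t2^{-b|J|/2}.$$

Put $k=\lfloor12t/b\rfloor$. There are at most $(n+1)^k\le e^{t/(2c_3)}$ sets of size at most $k$, and for these we use the first bound. By the second bound, the larger sets contribute at most
$$2e^t\sum_{j>k}n^j2^{-bj/2}\le2e^t2^{-b(k+1)/4}\le2e^t2^{-3t}\le2e^{-t}.$$
Thus (4) is at most $4C\exp(C/s+1-t/(2c_3))+4e^{-t}$, which proves the claim. □

We now bound the surprise of $\pi$. Fix $r$, $a$ and $a'$. At a node $v$, the players' two numbers are the next-bit probabilities of $M$ and $\bar M$. The next step multiplies $\sqrt{\bar M/M}$ by a factor whose expectation is $1-\mathrm h^2(p_v,q_v)/2$. By induction on the depth,
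$$\mathbb E\Big[e^{S/2}\sqrt{\bar M(T)/M(T)}\Big]\le1.$$
Outside $\mathcal E$, we have $M(T)/\bar M(T)\le e^{2t}$. Markov's inequality therefore gives, for every $u$,
$$\Pr_{\lambda_u}[S>2t+10]\le0.01+e^{-5}<0.02.$$

Apply Theorem 2.4 with budget $2t+10$ and error $0.01$. The predictions are public, so the resulting protocol has a public output. It uses $(1+C/s)\log^{O(1)}(2C)$ bits and errs with probability at most $\varepsilon+0.03$ under every $\lambda_u$.

It remains to handle worst-case inputs to $g\circ\mathrm{IP}_{b-2}$. Carol appends $(1,0)$ to each block and Dave appends $(0,1)$. This preserves the inner products and makes every block nonzero. They then replace $(a_j,a'_j)$ by $(G_ja_j,G_j^{-\top}a'_j)$, for independent public uniform matrices $G_j\in\mathrm{GL}_b(\mathbb F_2)$.

This action is transitive on pairs of nonzero vectors with a given inner product. Indeed, a change of basis takes any such pair to $(e_1,e_1)$ or to $(e_1,e_2)$. The new input is thus distributed as $\lambda_u$ conditioned on having no zero block. That distribution is within $4n2^{-b}\le0.01$ of $\lambda_u$, which completes the proof. □

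*Proof of Theorem 2.1.* Let $C_0=\mathrm R_\varepsilon(g\circ\mathrm{IP}_b\circ f)$. If $C_0>n\mathrm R(f)$, the inequality holds because $\mathrm R^{\rm dt}_{\varepsilon+0.1}(g)\le n$. So assume $C_0\le n\mathrm R(f)\le n(m+1)$.

There is a public-coin protocol with alternating bits and length $C=2C_0+2$. Put $\ell=C+2Nm$ and $s=\mathrm R(f)/\log^{c_2}(\ell N)$. Note that $\log(\ell N)=O(\log(2nm))$.

If $s\ge1$, the inequality follows from Lemma 4.1 and Theorem 2.2.

If $s<1$, then $\mathrm R(f)\le\log^{O(1)}(2nm)$. Since $f$ is nontrivial, some input of Alice lets Bob choose the answer, and some input of Bob lets Alice choose it. Using these for the left and right instances gives $\mathrm R_\varepsilon(g\circ\mathrm{IP}_b)\le C_0$. Theorem 2.2 again yields the inequality.

Now let $g$ be Boolean and nonconstant, and take $\varepsilon=1/3$. Copies of one instance with answer $z$, together with fixed instances, let the players set any input bit of $g$ to $0$, $1$, $z$ or $1\oplus z$. Choosing two inputs on which $g$ differs shows that $C_0\ge\mathrm R(f)$. This absorbs the additive 1, and error reduction for $g$ gives the lower bound.

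For the upper bound, simulate a decision tree for $g$. Answer each query by solving $2b$ instances of $f$, each with error $O(1/(nb))$. □

# A Proof of the Compression Theorem

Smoothing and rejection sampling in stages are due to Barak, Braverman, Chen and Rao [4]. Decoding a sample from a hash and a public list follows Braverman and Rao [7]. We also need a sample whose *prefixes* can be decoded, even when the players disagree about its later bits.

Fix the public string and the inputs. Here "polylog" means $\log^{O(1)}(\ell/\varepsilon)$.

**Smoothing.** Replace each bit by $k=O(\log(\ell/\varepsilon))$ independent noisy copies, each flipped with probability $1/3$, and follow their majority. The listener predicts the copies by Bayes' rule, starting from the original prediction. All the players' numbers now lie in $[1/3,2/3]$. The law of the decoded path changes by at most $\varepsilon/10$.

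For two laws $\alpha,\beta$ of a pair $(U,V)$,
$$\mathbb E_{U\sim\alpha}\,\mathrm h^2(\alpha_{V|U},\beta_{V|U})\le4\,\mathrm h^2(\alpha,\beta).$$
This follows by taking norms in the identity
$$\sqrt{\alpha_U}\big(\sqrt{\alpha_{V|U}}-\sqrt{\beta_{V|U}}\big)=\big(\sqrt\alpha-\sqrt\beta\big)+\big(\sqrt{\beta_U}-\sqrt{\alpha_U}\big)\sqrt{\beta_{V|U}}.$$

Let $S'$ be the sum of $(p_v-q_v)^2$ along the smoothed path. By this inequality and data processing, the copies of one bit contribute in expectation at most $4k$ times its surprise. Apply Markov's inequality to the contributions of the bits at which the running surprise, including that bit, is at most $s$. With $s'=40ks/\varepsilon$, we get
$$\Pr[S'>s']\le\Pr[S>s]+\varepsilon/5.\tag{5}$$

Let $\ell'=2^L$ be the least power of two that is at least $k\ell$. Extend the tree indefinitely by levels with $p_v=q_v=1/2$. Let $\delta$ be a small constant times $(\varepsilon/\ell')^2$.

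The simulation proceeds in stages. Each stage considers the next $\ell'$ bits $V$ below the current node. Let $P$, $Q$ and $M$ be the laws of $V$ given by Alice's numbers, Bob's numbers and the owners' numbers, respectively.

**Stamps.** Put $\gamma=22(L+1)$. For real $\theta$, let $\psi_\theta(z)\propto e^{-|z-\theta|/\gamma}$ be a distribution on the integers.

We attach a *stamp* $Z_B$ to each dyadic interval $B\subseteq[\ell']$. The *content* of $B$ consists of its bits and the stamps of its proper dyadic subintervals. Generate the bits in order according to $P$. When the content of $B$ is complete, let $\theta_B^P$ be minus the natural logarithm of its conditional probability given the earlier bits, and draw $Z_B\sim\psi_{\theta_B^P}$.

This defines a law $\tilde P$ on stamped strings $W$. Define $\tilde Q$ and $\theta^Q_B$ from $Q$ in the same way. Let $W^d$ consist of the first $d$ bits and the stamps of the intervals inside $[d]$. Its probability under either law depends only on that law's next-bit probabilities along those $d$ bits.

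**Lemma A.1.** *We have $D_{KL}(\tilde P\|\tilde Q)\le e\,D_{KL}(P\|Q)$. If $D_{KL}(P\|Q)\le1$, then with $\tilde P$-probability at least $0.96$, every $d$ satisfies $\tilde Q(W^d)\ge e^{-100}\tilde P(W^d)$.*

*Proof.* Let $K_j$ be the divergence when only the stamps of intervals shorter than $2^j$ are retained. For an interval of length $2^j$, put $\Lambda_B=\theta_B^Q-\theta_B^P$. Under $\tilde P$, we have $\sum_B\mathbb E\Lambda_B=K_j$ and $\mathbb Ee^{-\Lambda_B}=1$.

The log-ratio of the two laws of $Z_B$ is bounded in absolute value by $\omega=2|\Lambda_B|/\gamma$. Their divergence is thus at most
$$\min(\omega,2\omega^2)\le\frac8\gamma\min(|\Lambda_B|,\Lambda_B^2)\le\frac{8e}\gamma\big(\Lambda_B+e^{-\Lambda_B}-1\big).$$
By the chain rule, $K_{j+1}\le(1+8e/\gamma)K_j$. There are $L+1$ levels, which gives the first assertion.

For the second, consider the first prefix that violates the inequality. This shows that the bad event has $\tilde Q$-probability at most $e^{-100}$. By data processing, its $\tilde P$-probability is at most $(e+\ln2)/100<0.04$. □

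Call $W$ *regular* if every $|Z_B-\theta^P_B|$ is at most a suitable constant times $\gamma\ln(\ell'/\delta)$. This has $\tilde P$-probability at least $1-\delta$.

Let $\zeta(W^d)$ be the sum of the stamps of the at most $L+1$ maximal dyadic intervals in $[d]$. Over these intervals,
$$-\ln\tilde P(W^d)=\sum_B\big(\theta^P_B-\ln\psi_{\theta^P_B}(Z_B)\big).$$
So there is $h=\text{polylog}$ such that $|\ln\tilde P(w)+\zeta(w)|\le h$ for every nonempty prefix $w$ of a regular string. In other words, each such prefix displays its own approximate probability.

Define the public weights $\rho(\emptyset)=1$ and $\rho(w)=e^{h-\zeta(w)}\ell'/\delta^2$. Nonempty prefixes of regular strings satisfy
$$e^{-2h}\delta^2/\ell'\le\tilde P(w)/\rho(w)\le\delta^2/\ell'.\tag{6}$$
Put $\kappa=e^{-100-2h}\delta^2/\ell'$. Call a prefix *plausible* if each of its nonempty prefixes $w$, itself included, satisfies $\tilde Q(w)\ge\kappa\rho(w)$.

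**Lemma A.2.** *Using public coins, Alice can sample $W$ from a law within $O(\delta)$ of $\tilde P$ so that, except with probability $O(\delta)$, the following holds for all $d$. From a message of polylog bits, Bob learns whether $W^d$ is plausible, and recovers it if it is.*

*Proof.* Publicly generate counts $n(w)$, starting with $n(\emptyset)=1$. Given the counts at one depth, draw independently, for each one-step extension $w'$ of each $w$,
$$n(w')\sim\text{Poisson}\big(n(w)\rho(w')/\rho(w)\big).$$
Then $\mathbb En(w)=\rho(w)$. Alice picks a regular $W$ with probability proportional to the weight $n(W)\tilde P(W)/\rho(W)$. Every prefix of her choice has positive count.

Let $G(w)$ be the $\tilde P$-probability of the regular strings extending $w$. The sums $\Xi_d=\sum_{w\text{ of depth }d}n(w)G(w)/\rho(w)$ form a martingale with $\Xi_0\in[1-\delta,1]$. By (6), its $d$th increment has variance
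$$\sum_{w\text{ of depth }d}G(w)^2/\rho(w)\le\delta^2/\ell'.$$
So the total weight satisfies $\mathbb E|\Xi_{\ell'}-1|\le2\delta$. Each regular $W$ has expected weight $\tilde P(W)$. Normalizing the weights changes them by $|\Xi_{\ell'}-1|$ in $\ell_1$ norm, and $\Pr[\Xi_{\ell'}=0]\le2\delta$. Alice's choice is therefore within $O(\delta)$ of $\tilde P$.

Bob lists the plausible prefixes of depth $d$ with positive count. The expected size of this list is at most $\sum_w\tilde Q(w)/\kappa=1/\kappa$. Alice sends an independent public hash of $W^d$, with $\lceil\log(\ell'/(\kappa\delta))\rceil$ bits. The probability of a false match at any depth is at most $\delta$. □

**Stopping.** Put $\beta=1/(1000\ln(1/\delta))$ and $\eta=1/(100(L+1))$. Let $S_d$ be the sum of $(p_v-q_v)^2$ over the first $d$ steps of $V$.

Once both players know $V_{\le d}$, this is a squared Euclidean distance between vectors that they hold. The sketch of [1], rounded to polylogarithmic precision, gives an estimate $\hat S_d$ using polylog bits. The estimate depends only on $V_{\le d}$ and fresh public coins. For each fixed path, with probability $1-\delta$ all the estimates are *accurate*, meaning that
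$$|\hat S_d-S_d|\le\eta(S_d+\beta)\quad\text{for all }d.$$

Let $\operatorname{val}(d)$ be the exponent of 2 in $d$, and put $\beta_d=\beta\,(2-\operatorname{val}(d)/(L+1))$. Call $d$ *marked* if $W^d$ is implausible, or $\hat S_d>\beta_d$, or $d=\ell'$. Let $\tau$ be the first marked index. Given the sketching coins, it is a stopping time.

Suppose the estimates are accurate. If $d<d'$, $\operatorname{val}(d)<\operatorname{val}(d')$ and $d$ is marked, then $d'$ is marked. Indeed, implausibility persists, and $\hat S_d>\beta_d$ implies $\hat S_{d'}>\beta_d-6\eta\beta>\beta_{d'}$.

The midpoint of a dyadic interval has larger valuation than every earlier point of that interval. Binary search therefore finds $\tau$ with $L$ tests, each using Lemma A.2 and a sketch. Afterwards Bob knows $V_{<\tau}$, and Alice sends $V_\tau$. Accuracy also gives $S_{\tau-1}\le3\beta$, and gives $S_\tau\ge\beta/2$ if $\tau$ is marked by its estimate.

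**One stage.** Let $\tilde M$ generate the bits according to $M$ and the stamps by Alice's rule. A *stopped outcome* consists of the sketching coins and $W^\tau$. Its probabilities under $\tilde M$ and $\tilde P$ have ratio
$$\varrho=M(V_{\le\tau})/P(V_{\le\tau}).$$

Under $M$, each increment of $\ln(M/P)$ has absolute value at most $3|p_v-q_v|$ and conditional mean at most $4.5(p_v-q_v)^2$. Stop this process just before $S_d$ would exceed $3\beta$. By Azuma's inequality with predictable increment bounds, it exceeds 1 with probability at most $\delta$. The last step multiplies the ratio by at most 2. Hence $\varrho\le6$ except with $\tilde M$-probability $2\delta$.

The players sample a stopped outcome using Lemma A.2 and accept it with probability $\min(1,\varrho/6)$. Since $\ln\varrho$ is a sum of one number known to each player, polylog bits implement this test to accuracy $O(\delta)$. They repeat with fresh coins until acceptance, making at most $O(\log(1/\delta))$ trials. The result is within $O(\delta\log(1/\delta))$ of a stopped outcome from $\tilde M$. The stage costs polylog bits, and the players advance along $V_{\le\tau}$.

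Say that a stage *stalls* if $\tau<\ell'$ and $S_\tau<\beta/2$. To bound this probability, let $Q'$ agree with $Q$ at the steps where $S_d<\beta/2$, and with $P$ afterwards. Then $D_{KL}(P\|Q')\le1$, and $\tilde Q'(W^d)=\tilde Q(W^d)$ whenever $S_d<\beta/2$.

By Lemma A.1 and (6), all these prefixes are plausible except with $\tilde P$-probability $0.04+\delta$. A stall thus has $\tilde P$-probability at most $0.04+2\delta$. Its $\tilde M$-probability is at most $6(0.04+2\delta)+2\delta<1/2$.

**Finishing the proof.** First suppose that every stage samples exactly from $\tilde M$. The stopping rule does not look ahead, so the concatenated path has the law of the smoothed protocol. Each stage advances at least one level, so at most $\ell'$ stages are needed.

If $S'\le s'$, at most $2s'/\beta+1$ stages fail to stall before the path is complete. Each stage fails to stall with conditional probability at least $1/2$. By a Chernoff bound, aborting after $O(s'/\beta+\log(1/\varepsilon))$ stages adds error at most $\Pr[S'>s']+\varepsilon/10$.

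Replacing the exact stages by the actual ones adds error $O(\ell'\delta\log(1/\delta))\le\varepsilon/10$. Together with the smoothing error and (5), this proves the stated error bound. The communication is $(s/\varepsilon)\cdot\text{polylog}$.

Finally, suppose the predictions are public. They remain public after smoothing. Let $P$ instead be the law defined by the predictions, and draw each proposal from it with public coins. Omit the stamps and the plausibility test, and keep the sketches and the acceptance test. The owner's number still differs from the proposal's by at most $|p_v-q_v|$, and $\ln\varrho$ still splits between the players, so the analysis is unchanged. The announced marks and acceptance bits now determine the path. □

# B Search Problems Need a Middle Layer

The following example adapts one of Gavinsky, Lee, Santha and Sanyal [13] from query complexity.

**Proposition B.1.** *There are a search problem $g$ on $n$ bits and a nontrivial partial function $f$ on $n$-bit inputs such that $\mathrm R^{\rm dt}_{1/2}(g)=\Omega(\sqrt n)$ and $\mathrm R(f)=\Omega(n)$, but $\mathrm R(g\circ f)\le2n$.*

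*Proof.* On input $z\in\{\pm1\}^n$, the problem $g$ asks for $w\in\{\pm1\}^n$ with $\langle w,z\rangle\ge2\sqrt n$. Suppose $z$ is uniform and at most $\sqrt n/10$ coordinates are queried. The unqueried coordinates must then contribute at least $1.9\sqrt n$. By Hoeffding's inequality, this has probability less than $0.17$.

Let $f(x,y)$ be the sign of $\langle x,y\rangle$ for $x,y\in\{\pm1\}^n$, under the promise $|\langle x,y\rangle|\ge10\sqrt n$. This is the Gap-Hamming problem, and $\mathrm R(f)=\Omega(n)$ by [10].

To solve $g\circ f$, the players choose an independent public random coordinate in each instance $i$. They exchange their two bits there and let $w_i$ be the product. Then $\langle w,z\rangle$ has mean at least $10\sqrt n$ and variance at most $n$. By Chebyshev's inequality, the error is at most $1/64$. □
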